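\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\renewcommand{\d}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\co}{\mathfrak{co}}
\newcommand{\Heis}{\mathsf{Heis}}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Essential Lorentzian structures without homogeneity]{Essential Lorentzian conformal structures without homogeneity, and compact conformal plane waves}
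\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth Lorentzian manifold of dimension at least $3$ has a dense open subset made of three pieces. On the first, all local conformal transformations preserve a metric; the second is conformally flat; the third is locally conformal to plane waves. This removes the homogeneity assumption from a theorem of Leistner, Mehidi and Zeghib. We then prove a Fried-type theorem for compact manifolds of the third kind, which solves a problem of Mehidi. It follows that the Lorentzian Lichnerowicz conjecture holds for all compact locally conformally homogeneous manifolds, complete or not.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A conformal manifold is \emph{essential} if its conformal group preserves none of its metrics. By the work of Ferrand and Obata \cite{Fe,Ob}, the only Riemannian examples are the round sphere and Euclidean space. The \emph{Lorentzian Lichnerowicz conjecture} \cite{DG} predicts that a compact essential Lorentzian manifold of dimension at least $3$ is conformally flat; see \cite{MP,FM3,DFMPZ} for progress in the analytic case. Its analogue in higher signature fails, already for locally homogeneous manifolds \cite{Fr15}. It also fails without compactness, because of the \emph{plane waves}
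\begin{equation}\label{pw}
g_Q=2\,\d u\,\d v+x^\top Q(u)x\,\d u^2+|\d x|^2,\qquad (u,x,v)\in X_Q=I\times\R^n\times\R,
\end{equation}
where $Q$ is a curve of symmetric matrices defined on an open interval $I$. The dilations $\delta_\lambda(u,x,v)=(u,\lambda x,\lambda^2v)$ are homotheties of $g_Q$ that fix the \emph{axis} $\{x=0,\,v=0\}$.

Alekseevsky and Galaev \cite{AG} proved that a simply connected Lorentzian manifold with a transitive essential conformal group is conformally flat or conformal to a plane wave. Leistner, Mehidi and Zeghib \cite[Theorem 1.1]{LMZ} extended this to a transitive pseudo-group of local conformal transformations: either the pseudo-group preserves a metric, or the manifold is conformally flat, or it is locally conformal to a plane wave. Our first result gives this trichotomy with no assumption on the orbits.

\begin{theorem}\label{A}
Let $(M,g)$ be a smooth connected Lorentzian manifold of dimension at least $3$, and let $\mathbf P$ be its pseudo-group of local conformal transformations. There are disjoint $\mathbf P$-invariant open sets $M_1,M_2,M_3$, whose union is dense, such that:
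\begin{enumerate}
\item $\mathbf P$ preserves a smooth metric in the conformal class of $g|_{M_1}$.
\item $M_2$ is the set of points near which $g$ is conformally flat.
\item $M_3$ is the set of points at which the Weyl tensor is non-zero and near which $g$ is conformal to a plane wave.
\end{enumerate}
If $(M,g)$ is real-analytic, exactly one of these sets is non-empty; if it is $M_3$, then $g$ is conformal to a plane wave near every point of $M$.
\end{theorem}

If $\mathbf P$ is transitive, one of the three sets is $M$, and we obtain a new proof of the trichotomy of \cite{LMZ}. In general one cannot avoid passing to a dense open set, even when $M$ is compact and analytic (Section \ref{sec-ex}).

Our second result describes the compact manifolds in the third case. It is an analogue of Fried's theorem \cite{Fried} on closed similarity manifolds, and again no homogeneity is assumed.

\begin{theorem}\label{B}
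Let $(M,g)$ be compact and connected. Assume that $M_3=M$, or that $(M,g)$ is real-analytic and $M_3\ne\emptyset$. Then, for some $Q$ defined on $\R$, the universal cover of $M$ is conformally diffeomorphic to $X_Q$ or to the complement of the axis in $X_Q$. In both cases $(M,g)$ is inessential.
\end{theorem}

\begin{corollary}\label{C}
Let $(M,g)$ be a compact connected Lorentzian manifold of dimension at least $3$ that is not conformally flat.
\begin{enumerate}
\item If $(M,g)$ is locally conformally homogeneous, it is inessential.
\item If $(M,g)$ is real-analytic, then $\Conf(M,g)$ preserves a smooth metric of the conformal class on a dense open invariant subset.
\end{enumerate}
\end{corollary}

Part (1) is the Lichnerowicz conjecture for locally conformally homogeneous manifolds. Mehidi \cite{Me} proved it for quotients of homogeneous spaces, that is, under a completeness assumption. In the same paper she asked whether the incomplete compact manifolds modeled on a homogeneous plane wave are Kleinian, whether they satisfy a Fried-type theorem, and whether they can be essential, and she announced future work on these questions. Theorem \ref{B} answers all three for models that are not conformally flat. Compact manifolds that carry a global plane wave \emph{metric} were known to be complete \cite{LS}. We do not prove the full conjecture: in part (2) it remains open whether the invariant metric can be chosen to extend to $M$.

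As in \cite{LMZ}, we use Gromov's theory to produce conformal vector fields with a zero, and as in \cite{AG,LMZ} we grade the conformal algebra by such a field. We then show that the derivative of this field has a kernel, and that this alone makes the metric conformal to its Penrose limit. In particular we obtain the direct proof of the latter fact that is asked for in \cite{LMZ}. The main step for Theorem \ref{B} is the injectivity of the developing map (Section \ref{sec-dev}). A volume estimate shows that almost every wave front contains only countably many incomplete null lines, and a divergence identity then rules out overlaps.

\section{Terminology}

Throughout, $\dim M=n+2\ge3$. We write $W$ for the $(1,3)$ Weyl tensor if $n\ge2$, and for the $(0,3)$ Cotton tensor if $n=1$. It is conformally invariant, and $M_2$ is the interior of its zero set. If $n\geq 2$ and $k$ is a null vector, $W(\cdot,k)k$ induces a symmetric endomorphism of $k^\perp/\R k$. The trace of its square is a conformal invariant, denoted by $\Theta(k)$.

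Let $Y$ be a conformal vector field, $\mathcal L_Yg=2\psi g$. It is determined by its $2$-jet at a point, and at every zero of $Y$ one has
\begin{equation}\label{hess}
\nabla^2_{\xi,\eta}Y=\d\psi(\xi)\eta+\d\psi(\eta)\xi-g(\xi,\eta)\operatorname{grad}\psi .
\end{equation}
A zero $p$ of $Y$ is \emph{dilating} if $\psi(p)\neq0$. A \emph{boost} is an element $H\in\so(T_pM)$ with eigenvalues $1,0,\dots,0,-1$. Its eigenlines for $\pm1$ are null.

\section{Plane waves}

\subsection{Basic properties}
We recall some standard facts \cite{GL,HS2,LMZ}, allowing plane waves to be flat. A Lorentzian metric has locally the form \eqref{pw}, with $\xi=\partial_v$, if and only if the nowhere zero null vector field $\xi$ satisfies
\begin{equation}\label{pwdef}
\nabla\xi=0,\qquad R(X,Y)=0,\qquad \nabla_XR=0\qquad\text{for all }X,Y\in\xi^\perp .
\end{equation}
We call $(u,x,v)$ a \emph{Brinkmann chart}. The levels of $u$ are totally geodesic, with affine coordinates $(x,v)$. The fields $\partial_{x^i}$ give a parallel frame of $\xi^\perp/\R\xi$, in which $R(\cdot,k)k$ has matrix $-Q(u)$ whenever $\d u(k)=1$. The components of the Weyl tensor are given by the trace-free part $Q_0$ of $Q$, and
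\begin{equation}\label{Theta}
\Theta(k)=|Q_0(u)|^2\,\d u(k)^4 .
\end{equation}

For $c\in\R$ and a solution $b:I\to\R^n$ of $b''=Qb$, the map
\[
h_{b,c}(u,x,v)=\big(u,\ x+b(u),\ v-b'(u)\cdot(x+\tfrac12b(u))+c\big)
\]
is an isometry. These maps form a Heisenberg group $\Heis$. It acts simply transitively on the null vectors $k$ with $\d u(k)=1$ based on a given level of $u$, and hence on the null geodesics transverse to the levels. It is normalized by the group $S$ of homotheties
\[
(u,x,v)\mapsto(u+\tau,\lambda Ox,\lambda^2v),
\]
where $\lambda>0$, $O\in\mathsf O(n)$ and $Q(u+\tau)=OQ(u)O^{-1}$ for all $u$. Conjugation by such a homothety replaces $(b,c)$ by
\begin{equation}\label{conj}
\big(\lambda O\,b(\cdot-\tau),\ \lambda^2c\big).
\end{equation}

\begin{lemma}\label{rigid}
\textup{(1)} If a nowhere zero $1$-form $\theta$ is parallel for both $g$ and $e^{2\sigma}g$, then $\d\sigma=0$.

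\textup{(2)} An isometry between connected open subsets of $X_Q$ that preserves $u$ and the frame $(\partial_{x^i})$ of $\xi^\perp/\R\xi$ is the restriction of an element of $\Heis$.
\end{lemma}

\begin{proof}
(1) We have $\d\sigma\otimes\theta+\theta\otimes\d\sigma=g(\d\sigma,\theta)g$. The left side has rank at most $2$, so both sides vanish.

(2) After composition with an element of $\Heis$, the isometry fixes a point and a null vector $k$ at that point with $\d u(k)=1$. It also fixes $\xi$ and acts trivially on $\xi^\perp/\R\xi$, so its derivative there is the identity.
\end{proof}

\subsection{Determining a plane wave by one conformal field}

\begin{lemma}\label{normal}
A Lorentzian metric
\begin{equation}\label{wt2}
2\alpha\,\d u\,\d v+\d x^\top h\,\d x+2(\beta x)\cdot\d x\,\d u+(x^\top qx+kv)\,\d u^2,
\end{equation}
in which the scalars $\alpha,k$ and the matrices $h,\beta,q$ depend only on $u$, is a plane wave. If $k=0$, any primitive of $\alpha\,\d u$ is the first coordinate of a Brinkmann chart. This applies in particular to $\alpha(u)g_Q$ with $\alpha>0$.
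\end{lemma}

\begin{proof}
The signature forces $\alpha\ne0$ and $h>0$. Each of the following changes preserves the form \eqref{wt2}. Using $w(u)v$ as a new coordinate, where $w'/w=k/2\alpha$, makes $k=0$. Reparametrizing $u$ makes $\alpha=1$. A $u$-dependent linear change of $x$ makes $h=\1$. Substituting $O(u)x$ for $x$, where $O'=-\frac12(\beta-\beta^\top)O$ and $O$ is orthogonal, makes $\beta$ symmetric. Finally the coordinate $v+\frac12x^\top\beta x$ makes $\beta=0$.
\end{proof}

The next statement is close to the descriptions of plane waves by homotheties in \cite{Al,HS1}, and to the analysis of balanced zeros of analytic conformal fields in \cite{DFMPZ}. We need it for conformal fields of smooth metrics.

\begin{proposition}\label{balanced}
Let $n\ge2$, and let $Y$ be a conformal vector field with $Y(p)=0$ and $\nabla Y|_p=\1+H+K$, where $H$ is a boost and $K\in\so(\ker H)$. Let $He=-e$, and assume that $\Theta(e)\neq0$. Then $g$ is conformal to a plane wave near $p$.
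\end{proposition}

\begin{proof}
The local flow $\phi^t$ of $Y$ fixes $p$ and $e$, so it preserves the unparametrized null geodesic $\gamma$ tangent to $e$. It also preserves the parametrization given by $\Theta(\dot\gamma)=1$. Hence $Y$ vanishes along $\gamma$ near $p$, and \eqref{hess} gives $0=\nabla^2_{e,e}Y=2\,\d\psi(e)e$. Since $e$ spans the kernel of $\nabla Y|_p$, there is a function $\sigma$ with $\d\psi_p=-\d\sigma_p\circ\nabla Y|_p$. Replacing $g$ by $e^{2\sigma}g$ replaces $\psi$ by $\psi+Y\sigma$, so we may assume that $\d\psi_p=0$. By (A2) in the appendix, there are coordinates centered at $p$ in which
\[
Y=(x+Kx)\cdot\partial_x+2v\,\partial_v .
\]
As in \cite[Section 2.2]{DFMPZ}, the metric $\hat g\in[g]$ with $|\det\hat g|=1$ in these coordinates satisfies $(\phi^t)^*\hat g=e^{2t}\hat g$. This holds for all $t\le0$ on a fixed neighborhood of $p$.

Choose $t_j\to-\infty$ with $e^{t_jK}\to\1$, and put $\eps_j=e^{t_j}$. Then
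\begin{equation}\label{PL}
\hat g=\lim_{j\to\infty}\eps_j^{-2}\delta_{\eps_j}^*\hat g .
\end{equation}
By Taylor's formula, $\eps^{-2}\delta_\eps^*\hat g=\eps^{-2}g_0+\eps^{-1}g_1+g_2+O(\eps)$, where $g_i$ is polynomial in $(x,v)$ and $\delta_\eps^*g_i=\eps^ig_i$. So $g_0=g_1=0$ and $\hat g=g_2$, which has the form \eqref{wt2}.
\end{proof}

\section{Isotropy algebra and reductions}

Fix $p$ with $W_p\neq0$, and let $\mathfrak a\subset\co(T_pM)$ be the annihilator of $W_p$. It contains $\nabla Y|_p$ for every conformal field $Y$ vanishing at $p$. In the two lemmas below we assume that $\mathfrak a\not\subset\so(T_pM)$. The first is the usual boost weight argument.

\begin{lemma}\label{boost}
There is an $\mathfrak a$-invariant null line $N$ such that every $A\in\mathfrak a\cap(\1+\so(T_pM))$ has the form
\[
A=\1+(1+\mu)H+K,\qquad \mu\ge0,
\]
where $H$ is a boost that is the identity on $N$, and $K\in\so(\ker H)$. If $\mu=0$, then $n\ge2$ and $\Theta(e)\ne0$ for every $e\neq0$ with $He=-e$.
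\end{lemma}

Thus the eigenvalues of $A$ have real parts $2+\mu,\,1,\dots,1,\,-\mu$.

\begin{proof}
The hyperbolic part of $A$ in the Jordan decomposition is $\1+bH$, for a boost $H$ and some $b\ge0$, and it also annihilates $W_p$. The identity acts on $W_p$ by $-w$, where $w=2$ if $n\ge2$ and $w=3$ if $n=1$. So $b>0$ and $H\cdot W_p=jW_p$ with $j=w/b$. By the skew-symmetries of $W$ we have $j\in\{1,2\}$, whence $b\ge1$. The rest of $A$ commutes with $H$ and has no hyperbolic part, so it lies in $\so(\ker H)$. If $b=1$, then $w=j=2$. In that case $W_p$ is determined by its components $W(y,e,e,y')$ with $y,y'\in\ker H$, so $\Theta(e)\neq0$.

Let $N=\ker(H-\1)$. The sum $F_N$ of the eigenspaces of $H$ with positive eigenvalue in the space of tensors depends only on $N$, because the null rotations fixing $N$ preserve it. If $N'\neq N$ is another null line, a boost with eigenlines $N$ and $N'$ shows that $F_N\cap F_{N'}=0$. Since $W_p\in F_N$, the line $N$ is determined by $W_p$.
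\end{proof}

\begin{lemma}\label{faithful}
A conformal field $Z$ with $Z(p)=0$ and $\nabla Z|_p=0$ vanishes near $p$.
\end{lemma}

\begin{proof}
Write $\mathcal L_Zg=2\psi g$. Differentiating $\mathcal L_ZW=0$ at $p$ shows that $A_\xi=\nabla_\xi\nabla Z$ lies in $\mathfrak a$ for all $\xi\in T_pM$. If $\xi$ is null and $\d\psi(\xi)=1$, then \eqref{hess} gives $A_\xi\in\1+\so(T_pM)$ and $A_\xi\xi=2\xi$, so $\xi\in N$. If $\d\psi_p\neq0$, such vectors $\xi$ do not all lie on one line. Hence $\d\psi_p=0$, and the $2$-jet of $Z$ vanishes.
\end{proof}

\begin{proposition}\label{open}
Let $U$ be a non-empty open set on which $W$ has no zero. If every point of $U$ is a dilating zero of a local conformal field, then $U$ meets $M_3$.
\end{proposition}

\begin{proof}
The dimension of the space of germs of conformal fields is bounded and lower semicontinuous. After shrinking $U$ we may therefore assume that $U$ is connected, that all these germs extend to $U$, and that the resulting Lie algebra $\g$ has orbits of constant dimension. Fix $p\in U$, with isotropy algebra $\h$. Choose $Y\in\h$ such that $A=-\nabla Y|_p$ lies in $\1+\so(T_pM)$, and write $A$ as in Lemma \ref{boost}. By Proposition \ref{balanced}, applied to $-Y$, it suffices to show that $\mu=0$.

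If the orbits are not open, there is a local function $F$ with $\d F_p\ne0$ and $YF=0$. Then $\d F_p\circ A=0$, so $\mu=0$.

Suppose that the orbits are open and that $\mu>0$. Grade $\g=\bigoplus\g^j$ by the real parts $j$ of the eigenvalues of $\ad Y$. On $\g/\h=T_pM$ the map $\ad Y$ induces $A$, with weights $-\mu$, $1$, $2+\mu$. By the two lemmas, $\h$ embeds in the stabilizer of $N$ in $\co(T_pM)$, where the weights are $0$ and $1+\mu$. These five numbers are distinct, so
\[
\h=\g^0\oplus\g^{1+\mu},\qquad \mathfrak m:=\g^{-\mu}\oplus\g^1\oplus\g^{2+\mu}\cong T_pM .
\]
We claim that $\mathfrak m$ is abelian. Let $e$ span $\g^{-\mu}$, let $z$ span $\g^{2+\mu}$, and let $y,y'\in\g^1$. Then
\[
[y,z]\in\g^{3+\mu}=0,\qquad [e,y]\in\g^{1-\mu},\qquad [y,y'],\,[e,z]\in\g^2 .
\]
This proves the claim unless $\mu=1$, which we now assume.

The element $k=[e,y]\in\g^0$ acts on $T_pM$ by an endomorphism that commutes with $H$ and whose hyperbolic part annihilates $W_p$. This endomorphism is therefore $c(\1+2H)+K'$, with $c\in\R$ and $K'\in\so(\ker H)$. The eigenvalues of $\ad k$ on $\g^j$ have real part $cj$. Since $k$ is a commutator,
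\[
0=\tr\ad k=c\,(n+2+2\dim\g^2),
\]
so $c=0$. Hence $[k,e]=0$, and the Killing form gives $\langle k,k\rangle=\langle[k,e],y\rangle=0$. As the eigenvalues of $\ad k$ are purely imaginary, they all vanish. Thus $K'=0$ and $k=0$. The Jacobi identity now shows that $[y,y']$ commutes with $e$, and that $[e,z]$ commutes with $\g^1$. But $\g^2$ acts on $T_pM$ by null rotations $z\wedge w$ with $w\in\ker H$, and such a map is zero if it kills $e$ or $\ker H$. This proves the claim.

A basis of $\mathfrak m$ consists of the coordinate fields of a chart at $p$. The metric of $[g]$ with $|\det|=1$ in this chart has constant coefficients, which contradicts $W_p\ne0$.
\end{proof}

\section{Proof of Theorem \ref{A}}

\subsection{The smooth case}
We use the Cartan bundle $\widehat M$, its structure group $P$, the character $\nu$ and the map $\kappa:\widehat M\to\mathcal W$ from the appendix. Let $\mathcal W_0\subset\mathcal W$ be the set of vectors whose stabilizer lies in $\ker\nu$. It is semi-algebraic and $P$-invariant. By (A3) it contains a semi-algebraic set $\Sigma$ that meets each of its orbits exactly once. The formula $F(q\cdot w)=\nu(q)$, for $q\in P$ and $w\in\Sigma$, defines a positive equivariant semi-algebraic function on $\mathcal W_0$.

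Let $M_1$ be the set of points with a neighborhood over which $\kappa$ takes values in $\mathcal W_0$ and $F\circ\kappa$ is smooth. This set is open and $\mathbf P$-invariant, and $F\circ\kappa$ defines a $\mathbf P$-invariant metric on it. Each point of $M_2\cup M_3$ is fixed by a local conformal map of ratio different from $1$, so the three sets are disjoint.

Let $U$ be a non-empty open set that misses $M_2$. Shrink it so that $U\subset M^{\rm int}$ and $W$ has no zero on $U$. By (A3), $\mathcal W$ is a finite union of embedded submanifolds, each of which either misses $\mathcal W_0$, or lies in $\mathcal W_0$ and has $F$ smooth on it. Their preimages under $\kappa$ are locally closed, so one of them contains a non-empty open subset of $\widehat M|_U$. Let $U'\subset U$ be the projection of this subset.

If the submanifold lies in $\mathcal W_0$, then $U'\subset M_1$ by equivariance. Otherwise, for $\hat p$ above $p\in U'$, the character $\nu$ is non-trivial on the stabilizer of $\kappa(\hat p)$. This group has finitely many components, so $\d\nu$ is non-zero on its Lie algebra. By (A1), $p$ is a dilating zero of a local conformal field. Proposition \ref{open} shows that $U'$ meets $M_3$. Hence $M_1\cup M_2\cup M_3$ is dense.

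\subsection{The analytic case}
If $M_2\neq\emptyset$, then $M_2=M$. Assume that $M_3\ne\emptyset$. We show that $g$ is conformal to a plane wave near every point. Then $M_3=\{W\neq0\}$ is dense, and the proof is complete.

In a conformal Brinkmann chart, the Lie algebra of $\Heis$ is spanned by $\xi=\partial_v$ and the fields $Y_b=b\cdot\partial_x-(b'\cdot x)\partial_v$. By (A4) they extend to analytic conformal fields on the universal cover $\tM$, where they still satisfy $g(\xi,\xi)=g(\xi,Y_b)=0$.

The field $\xi$ has no zero. Indeed, at a zero the image of $\nabla\xi\in\co(1,n+1)$ would be totally null, so of dimension at most $1$. This forces $\nabla\xi=0$ at that point. As $\xi$ is linearizable by (A4), it would vanish identically.

Let $p\in\tM$. For some $b$ we have $Y_b(p)\notin\R\xi(p)$. Otherwise, after subtracting constant multiples of $\xi$, all the $Y_b$ would vanish at $p$, and so would their brackets, which span $\R\xi$. Thus $g(Y_b,Y_b)>0$ at $p$. Put $g_b=g/g(Y_b,Y_b)$ wherever this is defined. In the original chart $g_b=|b(u)|^{-2}g_Q$, so $(g_b,\xi)$ satisfies \eqref{pwdef} there, by Lemma \ref{normal}. Write these equations as $\nabla\xi=0$, $\xi^\flat\wedge R=0$ and $\xi^\flat\wedge\nabla R=0$. After multiplication by a power of $g(Y_b,Y_b)$ they are analytic on $\tM$. So they hold near $p$. \qed

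\begin{remark}
The limit in \eqref{PL} is the Penrose limit along $\gamma$. So the plane wave is obtained directly as a Penrose limit, without first constructing its Killing fields. If $\mathbf P$ is transitive, the plane wave can be taken locally homogeneous, as in \cite{LMZ}. Indeed, Lemma \ref{normal} allows the normalization $|Q_0|=1$. The elements of $\mathbf P$ then preserve $\pm\d u$, so they are homotheties by Lemma \ref{rigid}, and composing them with dilations gives isometries.
\end{remark}

\section{Towards a Fried-type theorem}\label{sec-dev}

In this section and the next, $(M,g)$ satisfies the hypotheses of Theorem \ref{B}. In particular $n\geq2$, and $M$ is covered by conformal Brinkmann charts.

\subsection{The developing map}

\begin{lemma}
There is a nowhere zero $1$-form $\theta$ on $M$, defined up to sign and invariant up to sign under $\Conf(M,g)$, such that every point has a conformal Brinkmann chart with $\d u=\pm\theta$.
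\end{lemma}

\begin{proof}
By Lemma \ref{normal}, it suffices to find an invariant $\pm\theta$ that is locally $\pm\alpha(u)\,\d u$ with $\alpha$ smooth and positive. By \eqref{Theta}, the expression $|Q_0|^{1/2}|\d u|$ is independent of the chart and conformally invariant. This settles the case $M_3=M$.

In the analytic case the zeros of $Q_0$ have finite order, so $Z=\{W=0\}$ is a compact hypersurface, which we may assume non-empty. Let $\Delta(p)$ be the infimum of $\int|Q_0|^{1/2}|\d u|$ over the paths from $p$ to $Z$. This function is invariant. It is bounded away from $0$ outside any neighborhood of $Z$. Near a point of $Z$ where $Q_0$ has a zero $u_0$ of order $m$,
\[
\Delta=\Big|\int_{u_0}^u|Q_0|^{1/2}\Big|=|w(u)|^{1+m/2},
\]
with $w$ smooth and $w'\neq0$. Thus $|\d w|$ is well defined and invariant on $\{\Delta<\eps\}$ for small $\eps$. Choose a smooth $\chi\ge0$ that equals $1$ near $0$ and is supported in $[0,\eps)$, and take $\alpha=(|Q_0|^2+\chi(\Delta)\,w'^4)^{1/4}$.
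\end{proof}

Fix the sign of $\theta$ on $\tM$. Let $\widehat\Gamma$ be the group of those lifts of elements of $\Conf(M,g)$ that preserve $\theta$, and let $\Gamma\triangleleft\widehat\Gamma$ be its subgroup of deck transformations. The index of $\widehat\Gamma$ in the group of all lifts is at most $2$. So, by averaging, inessentiality will follow once we find a $\widehat\Gamma$-invariant metric in the conformal class. From now on $M$ denotes the compact manifold $\tM/\Gamma$.

Write $\theta=\d u$ on $\tM$. The flow of a vector field on $M$ on which $\theta$ equals $1$ identifies $\tM$ with $\R\times u^{-1}(0)$. In particular the levels of $u$, which we call \emph{leaves}, are connected. By Lemma \ref{rigid}(1), the local plane wave metrics for which $\theta$ is parallel can be scaled to form a global metric $\tilde g=r^2g$ on $\tM$, with $r>0$.

Fix a parallel orthonormal frame of the flat bundle $\xi^\perp/\R\xi$, and use only Brinkmann charts of $\tilde g$ with first coordinate $u$ that induce this frame. Their matrices $Q$ are given by the curvature, so they form a single function of $u\in\R$. By Lemma \ref{rigid}(2), continuing one chart gives a local isometry
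\[
D=(u,x,v):(\tM,\tilde g)\longrightarrow X_Q .
\]
Each $f\in\widehat\Gamma$ is a homothety of $\tilde g$, of some ratio $\lambda(f)$. It translates $u$ by some $\tau(f)$, and acts on the frame by a constant matrix $\lambda(f)O$. As it preserves the curvature, these data define an element of $S$. Hence $D\circ f=\rho(f)\circ D$ for a homomorphism $\rho:\widehat\Gamma\to S\ltimes\Heis$. For $\gamma\in\Gamma$ we have $r\circ\gamma=\lambda(\gamma)r$.

\subsection{Incomplete lines}
The field $V=r^2\partial_v$ descends to $M$, so its flow $\phi^t$ is complete. We call its orbits in $\tM$ \emph{lines}. On a line, $(u,x)$ is constant and $v$ is strictly increasing. The line is \emph{complete} if $v$ maps it onto $\R$.

Choose a complement of $\R V$ in $\ker\theta$ on $M$. Its lift is given by $\d v=a\cdot\d x$, for a smooth map $a:\tM\to\R^n$. On each leaf, $a\circ\gamma-\lambda Oa$ is constant for $\gamma\in\Gamma$. By compactness of $M$, there is a constant $C$ with
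\begin{equation}\label{da}
|\d a|\le C\big(|\d x|+r^{-1}|\d v-a\cdot\d x|\big)\qquad\text{on }\ker\theta,
\end{equation}
since $\gamma$ multiplies both sides by $\lambda(\gamma)$.

For $y\in\R^n$, let $E(p,y)$ be the endpoint of the geodesic from $p$ that $D$ maps onto the segment from $D(p)$ to $D(p)+(0,y,a(p)\cdot y)$. The curve $t\mapsto E(\phi^tp,y)$ runs along a line. The construction is $\Gamma$-equivariant, so there is $\delta>0$ such that, whenever $|y|\le\delta r(p)$, the point $E(p,y)$ is defined and
\begin{equation}\label{tube}
\frac{r(E(p,y))}{r(p)}\in[\tfrac12,2],\qquad
\frac{\d}{\d t}\Big|_{t=0}E(\phi^tp,y)\in[\tfrac12,2]\cdot V .
\end{equation}

\begin{lemma}\label{few}
For almost every $u_0\in\R$, the leaf $u^{-1}(u_0)$ contains at most countably many incomplete lines.
\end{lemma}

\begin{proof}
We treat the lines on which $v$ is bounded above. The others are handled by reversing the flow. The functions
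\[
\eta(t,p)=\frac{r(\phi^tp)}{r(p)},\qquad
\ell(t,p)=\int_0^t\eta(s,p)^2\,\d s=\frac{v(\phi^tp)-v(p)}{r(p)^2}
\]
descend to $\R\times M$. The volume of $g$ is $r^{-n-2}|\d u\,\d x\,\d v|$, so $\operatorname{div}_gV=-nV(\log r)$ and $\phi^t$ has Jacobian $\eta(t,\cdot)^{-n}$. Let $f_{\eps,T}(p)$ be the measure of the set of $t\ge0$ such that
\begin{equation}\label{cond}
\eps/8\le\eta(t,p)\le8\eps,\qquad \ell(t,p)\le T .
\end{equation}
We claim that
\begin{equation}\label{mass}
\int_Mf_{\eps,T}\,\d\vol_g\le(8\eps)^n\,8^4\,T\vol_g(M).
\end{equation}
Substitute $q=\phi^tp$. It then suffices to show that, for fixed $q$, the set $J_q$ of those $t\geq0$ for which $(t,\phi^{-t}q)$ satisfies \eqref{cond} has measure at most $8^4T$. This holds because, for every $t\in J_q$,
\[
\big|J_q\cap[0,t]\big|\,\frac{r(q)^2}{(8\eps)^2}\le\int_0^tr(\phi^{-s}q)^2\,\d s\le T\,r(\phi^{-t}q)^2\le T\,\frac{8^2r(q)^2}{\eps^2}.
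\]

Let $\mathcal O\subset\tM$ be a relatively compact open set that injects into $M$ and that $D$ identifies with a box $I\times B\times J$. Let $N_T(u)$ be the number of $x\in B$ such that $v\le T$ on the line containing $\{(u,x)\}\times J$. Countably many boxes and values of $T$ account for all the lines in question, so it suffices to show that $N_T(u)$ is finite for almost every $u\in I$. The positive constants $T_1,c_0,c_1$ below are independent of $u$, $x$ and $\eps$.

Let $p\in\mathcal O$ lie on such a line. Then $\ell(t,p)\le T_1$ for all $t$, so for $\eps<\frac12$ there is a first time $t_0>0$ with $\eta(t_0,p)=\eps$. As $V(\log r)$ is bounded, we have $t_0\ge c_0$ and $\eps\le\eta(t,p)\le2\eps$ on $[t_0-c_0,t_0]$. If $|y|\le\delta\eps\,r(p)$, then \eqref{tube} applies at $\phi^tp$ for all $t\in[0,t_0]$. Along the line through $E(p,y)$, time is thus changed by a factor of at most $2$, and $\eta$ by a factor of at most $4$. Therefore
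\[
f_{\eps,32T_1}(E(p,y))\ge c_0/2 .
\]
Let $v(p)$ range over the middle third of $J$. For small $\eps$, the points $E(p,y)$ cover a subset of $\{u\}\times B\times J$ whose measure is at least a constant times $\eps^n$. For finitely many distinct $x$ and small $\eps$, these subsets are disjoint. Hence
\[
c_1N_T(u)\le\liminf_{j\to\infty}\ j^n\int_{B\times J}f_{1/j,\,32T_1}(u,x,v)\,\d x\,\d v .
\]
By \eqref{mass} and Fatou's lemma, the right side is integrable over $I$.
\end{proof}

Call a leaf \emph{good} if it contains at most countably many incomplete lines. For $p$ in a leaf $L$, let $U(p,R)$ be the component of $p$ in $L\cap\{|x-x(p)|<R\}$. It depends only on $R$ and on the line through $p$.

\begin{lemma}\label{slab}
If $p$ lies on a good leaf, then $D$ is injective on $U=U(p,\delta r(p))$.
\end{lemma}

\begin{proof}
Let $U_0\subset U$ be the union of the lines through the points $E(p,y)$ with $|y|<\delta r(p)$. It is open, and $D$ is injective on it. Let $\mathcal C\subset\R^n$ be the countable set of values of $x$ on the incomplete lines of the leaf, and put $U'=U\setminus x^{-1}(\mathcal C)$. Since $n\ge2$, the set $U'$ is connected and dense in $U$. Moreover $D(U')\subset D(U_0)$. So if points $q_j\in U_0$ converge to $q\in U'$, then $q=(D|_{U_0})^{-1}(D(q))\in U_0$. Thus $U'\cap U_0$ is non-empty, open and closed in $U'$, which gives $U'\subset U_0$. Finally, a local diffeomorphism that is injective on a dense open set is injective.
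\end{proof}

\subsection{Injectivity}

\begin{proposition}\label{inj}
The developing map $D$ is injective.
\end{proposition}

\begin{proof}
Suppose that it is not.

\smallskip\noindent
\textbf{Step 1: an open set of complete lines.}
Since $D$ is a local diffeomorphism, there are a bounded open interval $I$ and a compact set that contains, for each $u_0\in I$, two distinct points of the leaf $u^{-1}(u_0)$ with the same image. Put $\tM'=u^{-1}(I+\tau(\Gamma))$.

Let $K_0$ be a compact set with $\Gamma K_0=\tM$. Whether $\tau(\Gamma)$ is discrete or dense, $u(K_0\cap\tM')$ is covered by finitely many intervals $I+\tau(\gamma_i)$. So every $\Gamma$-orbit in $\tM'$ meets $u^{-1}(I)\cap\bigcup_i\gamma_i^{-1}K_0$. This set and the pairs of points above lie in a subset $I\times K$ of $\R\times u^{-1}(0)$, with $K$ compact and connected. There $x$ and $1/r$ are bounded. By equivariance, we obtain a constant $C_1$ such that
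\begin{equation}\label{noninj}
\text{for all }p\in\tM',\quad D\text{ is not injective on }U(p,C_1r(p)).
\end{equation}
Comparing with Lemma \ref{slab} gives $\delta r(p)\le C_1r(\phi^tp)$ for all $t$, whenever $p\in\tM'$ lies on a good leaf. By Lemma \ref{few} and continuity, this holds on all of $\tM'$. Hence every line in $\tM'$ is complete.

\smallskip\noindent
\textbf{Step 2: the distance to the boundary.}
Each leaf $L\subset\tM'$ is now a product $\Sigma\times\R$, where $\Sigma=L\cap\{v=0\}$ and $x:\Sigma\to\R^n$ is a local diffeomorphism. For $q\in\Sigma$, let $\varrho(q)$ be the radius of the largest open ball $B$ centered at $x(q)$ over which $x$ has a section through $q$. Extend $\varrho$ to $\tM'$ by making it constant on lines. It is lower semicontinuous and satisfies $\varrho\circ\gamma=\lambda(\gamma)\varrho$. Since $D$ identifies $U(q,\varrho(q))$ with $B\times\R$, the map $E$ and \eqref{noninj} give
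\[
\delta r\le\varrho\le C_1r .
\]

By maximality, the section fails to extend to some $z\in\partial B$. For $q'$ in the image of the section it follows that
\begin{equation}\label{support}
\varrho(q)-|x(q')-x(q)|\le\varrho(q')\le|x(q')-z| ,
\end{equation}
with equalities at $q'=q$. So on $\Sigma$ the function $\varrho^2-|x|^2$ is continuous and has at every point a local affine majorant that touches it. It is therefore locally concave. In the Euclidean coordinates $x$, we get $\Delta(\varrho^2)\le2n$ as distributions, and \eqref{support} gives $|\nabla\varrho|=1$ almost everywhere. Consequently
\begin{equation}\label{div}
\operatorname{div}\big(\varrho^{-n-1}\nabla\varrho\big)=\varrho^{-n-2}\big(\tfrac12\Delta(\varrho^2)-(n+2)\big)\le-2\varrho^{-n-2}.
\end{equation}

\smallskip\noindent
\textbf{Step 3: integration.}
The following objects are $\Gamma$-invariant, and descend to $M'=\tM'/\Gamma$:
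\[
\d m=\varrho^{-n-2}|\d u\,\d x\,\d v|,\qquad
Z=\varrho\,\nabla\varrho\cdot(\partial_x+a\,\partial_v),\qquad
F=\varrho\,\nabla\varrho\cdot\partial_va .
\]
The measure $m$ is finite and non-zero on $M'$, while $Z$ and $F$ are bounded and measurable. Take a smooth compactly supported $\chi\ge0$ on $\tM$ with $\sum_{\gamma\in\Gamma}\chi\circ\gamma=1$. Then $\int_{\tM'}Z\chi\,\d m=0$. Integrating by parts on each leaf and using \eqref{div}, we find that this integral is at least $\int_{\tM'}(2-F)\chi\,\d m$. Thus
\begin{equation}\label{lower}
\int_{M'}F\,\d m\ge2\,m(M').
\end{equation}

\smallskip\noindent
\textbf{Step 4: the growth of $a$ along lines.}
Let $p_1,p_2$ lie on a line of $\tM'$ on which $\varrho=\varrho_0$ and $x=x_0$. Write $a_i=a(p_i)$ and $v_i=v(p_i)$. We claim that, for a uniform constant $C_2$,
\begin{equation}\label{growth}
|a_1-a_2|\le\max\Big(\frac{3\,|v_1-v_2|}{2\varrho_0},\ C_2\varrho_0\Big).
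\end{equation}
If $|a_1-a_2|$ exceeds the first term, there is $y$ with $|y|<\frac23\varrho_0$ and $v_1+a_1\cdot y=v_2+a_2\cdot y$. The two segments
\[
t\mapsto(x_0+ty,\ v_i+t\,a_i\cdot y),\qquad 0\le t\le1,
\]
lie in $U(p_1,\varrho_0)\cong B\times\R$ and have the same endpoint. On them $r\ge\varrho_0/(3C_1)$ by \eqref{support}. So \eqref{da} gives $|\d a/\d t|\le C(\varrho_0+2C_1|a-a_i|)$ on the $i$-th segment. By Gr\"onwall's inequality, $|a-a_i|$ is at most a uniform constant times $\varrho_0$ at the common endpoint. This proves \eqref{growth}.

The measurable flow $\Psi^t$ that adds $t\varrho^2$ to $v$ along each line commutes with $\Gamma$ and preserves $m$. For $T\ge C_2$, \eqref{growth} yields
\[
\int_0^TF\circ\Psi^t\,\d t=\varrho^{-1}\nabla\varrho\cdot(a\circ\Psi^T-a)\le\tfrac32T .
\]
Integrating over $M'$ gives $\int_{M'}F\,\d m\le\frac32m(M')$, which contradicts \eqref{lower}.
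\end{proof}

\section{Proof of Theorem \ref{B} and Corollary \ref{C}}

By Proposition \ref{inj}, we identify $\tM$ with an open set $\Omega\subset X_Q$, and $\widehat\Gamma$ with a subgroup of $S\ltimes\Heis$. Since $M$ is compact, $\tau(\Gamma)\ne0$.

\smallskip\noindent
\textbf{Case 1: $\log\lambda=c\tau$ on $\Gamma$ for some $c\in\R$.}
The metric $e^{-2cu}g_Q$ descends to $M$. The group $\widehat\Gamma$ acts on it by homotheties, and these are isometries because the volume of $M$ is finite. Taking this metric for $g$ makes $r=e^{cu}$ constant on leaves, so all lines are complete. Each leaf is thus $\Sigma\times\R$ with $\Sigma\subset\R^n$, and $\Sigma$ contains the ball of fixed radius $\delta r$ around each of its points. Hence $\Omega=X_Q$.

\smallskip\noindent
\textbf{Case 2: $(\tau,\log\lambda)(\Gamma)$ spans $\R^2$.}
We use a standard contraction argument; compare \cite[Section 3.1]{Me}. There are $\gamma_j\in\Gamma$ with $\lambda(\gamma_j)\to0$ and $\tau(\gamma_j)$ bounded. Taking quotients along a sparse subsequence, we may assume that $\tau(\gamma_j)\to0$. For $\gamma=\gamma_j$ with $j$ large, the map \eqref{conj} is a contraction. Solving first for $b$ and then for $c$, we see that $\gamma$ preserves exactly one transverse null geodesic. After composing $D$ with an element of $\Heis$, this geodesic is the axis, that is, $\gamma\in S$.

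Let $hs\in\Gamma$, with $h\in\Heis$ and $s\in S$. As $k\to+\infty$, the elements $\gamma^kh\gamma^{-k}$ tend to the identity, and the elements $\gamma^ks\gamma^{-k}$ stay in a compact set. Since $\Gamma$ is discrete, their products take finitely many values, and so $h=1$. Thus $\Gamma\subset S$. The axis is the only transverse null geodesic preserved by $\Gamma$, and $\widehat\Gamma$ normalizes $\Gamma$, so $\widehat\Gamma\subset S$.

For $p$ on the axis we have $\gamma_jp\to p$. As $\Gamma$ acts properly on $\Omega$, the axis is disjoint from $\Omega$. Put $\omega=(|x|^4+v^2)^{1/2}$. On the complement of the axis, $S$ preserves the Lorentzian metric $\omega^{-1}g_Q$, which proves inessentiality. It also preserves the Riemannian metric $\d u^2+\omega^{-1}|\d x|^2+\omega^{-2}\d v^2$. This metric is complete on $\Omega$ by cocompactness, so $\Omega$ is the whole complement of the axis. Theorem \ref{B} is proved. \qed

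\begin{proof}[Proof of Corollary \ref{C}]
In case (1), Theorem \ref{A} gives $M=M_1$ or $M=M_3$. In case (2), it shows that $M_1$ is dense or $M_3\neq\emptyset$. The first alternative gives the conclusion at once, and Theorem \ref{B} applies to the second.
\end{proof}

\section{On the sharpness of the results}\label{sec-ex}

Both cases of Theorem \ref{B} occur. Compact quotients of $X_Q$ are studied in \cite{Me}. If $Q$ is $1$-periodic and nowhere scalar, the quotient of the complement of the axis by $u\mapsto u+1$ and $\delta_2$ is an example of the second kind, on $\mathbb S^1\times\mathbb S^1\times\mathbb S^n$.

For smooth metrics with $n\geq2$, the three sets in Theorem \ref{A} can all be non-empty. It suffices to modify Minkowski space by a plane wave in a slab $0<u<1$, and in a disjoint ball so that $g(W,W)\neq0$ somewhere.

Finally, the trichotomy of \cite{LMZ} can fail on the whole of a compact analytic manifold. On $\{(u,x,y,v)\in\R^4:(y,v)\ne0\}$ consider
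\[
g_0=2\,\d u\,\d v+y^4\,\d u^2+\d x^2+\d y^2,
\]
a self-similar metric of the type found in \cite{Al}. The maps
\[
\gamma_\lambda(u,x,y,v)=(\lambda^{-1}u,\lambda x,\lambda y,\lambda^3v)
\]
multiply it by $\lambda^2$. For $\lambda=(3+\sqrt5)/2$, the map $\gamma_\lambda$ normalizes a lattice of translations in the variables $(u,x)$. The quotient $M$ by this lattice and $\gamma_\lambda$ is a torus bundle over a torus, and it carries the analytic metric $(y^6+v^2)^{-1/3}g_0$.

Here $\Theta=18\,(y\,\d u)^4$. The form $y\,\d u$ is closed on no open set, so $M_2=M_3=\emptyset$ by \eqref{Theta}. On the other hand, conjugating the maps $\gamma_\lambda$ by $v\mapsto v+1$ gives non-isometric local homotheties that fix $(0,0,0,1)$. So $\mathbf P$ preserves no metric on $M$, although no open subset of $M$ is conformally flat or conformal to a plane wave.

\appendix
\section{Results used on rigid structures}

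Let $\widehat M\to M$ be the Cartan bundle of $[g]$, with structure group $P=\mathsf{CO}(1,n+1)\ltimes\R^{n+2}$, and let $\nu:P\to\R_{>0}$ be the similarity ratio. Metrics in $[g]$ correspond to positive functions $f$ on $\widehat M$ with $f(\hat p\cdot q)=\nu(q)^{-1}f(\hat p)$. Local conformal maps and vector fields lift to $\widehat M$.

\smallskip\noindent
\textbf{(A1) Integrability} (\cite{Gr}, \cite{Pe}, \cite[Theorem 2.2]{Fr18}). The curvature and finitely many of its derivatives form a smooth map $\kappa$ from $\widehat M$ to an algebraic $P$-module $\mathcal W$. This map is $\mathbf P$-invariant, and $\kappa(\hat p\cdot q)=q^{-1}\kappa(\hat p)$. There is a dense open set $M^{\rm int}\subset M$ above which every vector in $\ker\d\kappa$ is a value of the lift of a local conformal field.

\smallskip\noindent
\textbf{(A2) Linearization} (see \cite{FM}). If $\mathcal L_Yg=2\psi g$, $Y(p)=0$ and $\d\psi_p=0$, then $Y$ is linear in suitable smooth coordinates at $p$. Indeed, its flow preserves the Levi-Civita connection at $p$, so its holonomy lies in $\mathsf{CO}(1,n+1)$, and the exponential map of the Cartan connection conjugates the flow to its derivative.

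\smallskip\noindent
\textbf{(A3) Semi-algebraic sets} (\cite[Chapter 6]{vdD}, \cite{BCR}). A semi-algebraic equivalence relation has a semi-algebraic set of representatives. Given a semi-algebraic function on a subset of $\R^N$, there is a finite partition of $\R^N$ into smooth embedded submanifolds, compatible with that subset, such that the function is smooth on each piece where it is defined.

\smallskip\noindent
\textbf{(A4) Analytic metrics.} On a simply connected analytic Lorentzian manifold of dimension at least $3$, every germ of conformal field extends to a global analytic conformal field \cite{Am}. If the manifold is not conformally flat, such a field is linearizable at each of its zeros \cite[Th\'eor\`eme 1.2]{FM}.

\end{document}
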